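\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\newtheorem{mainaddendum}[mainresult]{Addendum}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Wu}{W^{u}}
\newcommand{\Ws}{W^{s}}
\newcommand{\Wos}{W^{0s}}
\newcommand{\ds}{d^{s}}
\newcommand{\du}{d^{u}}
\newcommand{\dos}{d^{0s}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{A short proof of rigidity from the strong unstable foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

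\begin{document}
\maketitle

\begin{abstract}
Gogolev \cite{Gogolev} recently showed that two transitive Anosov flows with
equivalent strong unstable foliations, one of which has a $C^1$ unstable
distribution, are conjugate up to time rescaling unless a jointly integrable
stable subbundle is present. We give a short topological proof. It also shows
that the conjugacy always exists and that the $C^1$ hypothesis can be dropped.
\end{abstract}

\section{Results}
\label{sec:results}

Consider $C^1$ Anosov flows $X^t\colon M\to M$ and $Y^t\colon N\to N$ on closed
manifolds. An \emph{unstable equivalence} is a homeomorphism
$\varphi\colon N\to M$ which carries each strong unstable leaf of $Y^t$ onto a
strong unstable leaf of $X^t$. When one exists, the two foliations are called
\emph{equivalent}. Any conjugacy between $Y^t$ and $X^{\lambda t}$,
$\lambda>0$, is an unstable equivalence. The problem is to produce a conjugacy
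from an equivalence.

This is a topological counterpart of Ratner's rigidity of horocycle
flows~\cite{Ratner}. Marcus~\cite{Marcus} raised the problem and solved it for
geodesic flows of negatively curved surfaces, as did Abe~\cite{Abe}
independently. Burniol Clotet~\cite{Burniol} solved it for all transitive flows
in dimension three. In higher dimensions Gogolev proved the following.

\begin{mainresult}[{\cite[Theorem~1]{Gogolev}}]
\label{thm:main}
Suppose that the transitive Anosov flows $X^t$ and $Y^t$ have equivalent strong
unstable foliations and that the distribution $E^u_X$ is $C^1$. Then at least
one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For some $\lambda>0$ and some homeomorphism $\psi\colon N\to M$,
\[
  \psi\circ Y^t=X^{\lambda t}\circ\psi,\qquad t\in\R.
\]
\item Some non-zero continuous $DX^t$-invariant subbundle $E\subset E^s_X$ is
tangent to an $X^t$-invariant foliation $\mathcal F\subset\Ws_X$, and
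$E\oplus E^u_X$ is tangent to an $X^t$-invariant foliation whose leaves are
saturated by $\mathcal F$ and by $\Wu_X$.
\end{enumerate}
\end{mainresult}

Our purpose is to give a simpler proof. The argument of~\cite{Gogolev}, which
develops that of~\cite{Burniol}, splits according to whether $\varphi$ respects
the weak unstable foliations. If it does, a correction along unstable leaves
turns it into a conjugacy. Most of the work is in the other case. There a limit
of renormalized plaques yields a local integrability relation. The bundle $E$
is built from the differentials of unstable holonomies and is shown to have
constant rank and to be integrable. A further limiting argument shows that
$E\neq0$.

We need neither the splitting nor any of these steps. Instead we apply the same
correction twice, once along unstable leaves and once along stable leaves. The
stable correction is made possible by a compactness property of homeomorphisms
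preserving $\Wu$ (Proposition~\ref{prop:compact}), which comes from the
Borsuk--Ulam theorem. No holonomy is differentiated, and as a result we get
more.

\begin{mainaddendum}
\label{add:always}
Conclusion \textup{(i)} holds for any two transitive Anosov flows with
equivalent strong unstable foliations, whether or not $E^u_X$ is $C^1$.
\end{mainaddendum}

This answers Marcus' question for transitive flows in all dimensions. It was
known when $X^t$ is locally $su$-non-degenerate and when the stable leaves are
one-dimensional \cite[Addendum~2 and Theorem~3]{Gogolev}. We do not address the
question, also raised in~\cite{Gogolev}, of whether (ii) can be promoted to
integrability of $E^s_X\oplus E^u_X$.

The same proof gives \cite[Theorem~5]{Gogolev} without its hypotheses of
$su$-non-degeneracy and dynamical coherence.

\begin{mainresult}
\label{thm:extension}
Let $K$ be a compact Lie group and $\pi\colon M\to B$ a principal $K$-bundle
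with right action $R_k$. Let $X^t$ be a flow on $M$ which commutes with this
action, covers an Anosov flow, and has minimal strong unstable foliation. If
$Y^t\colon N\to N$ is a partially hyperbolic flow whose strong unstable
foliation is equivalent to that of $X^t$, then
\[
  \psi\circ Y^t=R_{k(t)}\circ X^{\lambda t}\circ\psi,\qquad t\in\R,
\]
for some $\lambda>0$, some continuous homomorphism $k\colon\R\to K$ and some
homeomorphism $\psi\colon N\to M$.
\end{mainresult}

\section{Preliminaries}
\label{sec:preliminaries}

Objects without a subscript belong to the Anosov flow $X^t$. Its strong stable,
strong unstable and weak stable foliations are $\Ws$, $\Wu$ and $\Wos$; the
words ``stable'' and ``unstable'' alone refer to the strong ones. We write $d$
for the Riemannian distance and $\ds,\du,\dos$ for the distances along leaves,
which are infinite between different leaves. There are $C,\chi,\kappa>0$ such
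that for all $t\geq0$
\begin{equation}\label{eq:rates}
\begin{aligned}
 \ds(X^tx,X^ty)&\leq Ce^{-\chi t}\ds(x,y), &
 \dos(X^tx,X^ty)&\leq C\dos(x,y),\\
 \du(X^{-t}x,X^{-t}y)&\leq Ce^{-\chi t}\du(x,y),\qquad &
 \du(X^tx,X^ty)&\leq Ce^{\kappa t}\du(x,y).
\end{aligned}
\end{equation}
We choose the constants to work for $Y^t$ too.

We use local product structure in the following form. If $y$ is close to $x$,
then there is a unique pair consisting of a small $\beta\in\R$ and a point $q$
with
\begin{equation}\label{eq:product}
 q\in\Ws_{\mathrm{loc}}(X^\beta x)\cap\Wu_{\mathrm{loc}}(y).
\end{equation}
The pair depends continuously on $(x,y)$, and $|\beta|$, $\ds(X^\beta x,q)$ and
$\du(q,y)$ tend to zero uniformly as $d(x,y)\to0$. Also, there is $r>0$ such
that
\begin{equation}\label{eq:transverse}
 \dos(x,y)\leq r\ \text{ and }\ \du(x,y)\leq r\quad\Longrightarrow\quad x=y.
\end{equation}

Apart from these basic facts we rely on two classical theorems.

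\begin{theorem}[Anosov alternative \cite{Anosov,Plante}]\label{thm:alternative}
If $X^t$ is a transitive Anosov flow, then either $\Wu$ is minimal, that is,
all its leaves are dense, or $X^t$ is a constant roof suspension of an Anosov
diffeomorphism. In the second case the closures of the unstable leaves are
$C^1$ hypersurfaces tangent to $E^s\oplus E^u$, and they are the fibers of a
continuous map $\theta\colon M\to\R/\Z$ with $\theta\circ X^t=\theta+t/a$ for
some $a>0$.
\end{theorem}

\begin{theorem}[Borsuk--Ulam \cite{Borsuk}]\label{thm:BU}
Every continuous map $S^m\to\R^m$ takes the same value at some pair of
antipodal points.
\end{theorem}

We also record an elementary fact about foliations.

\begin{lemma}\label{lem:leafwise}
Consider an equicontinuous family of maps $g$, defined on a compact union of
unstable leaves, which send unstable leaves into unstable leaves (of the same
flow or of another one). Then the family is uniformly equicontinuous for the
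leafwise distances, and for some $L$ independent of $g$,
\[
 \du(gx,gy)\leq L\bigl(1+\du(x,y)\bigr).
\]
\end{lemma}

\begin{proof}
The image of a small leafwise ball has uniformly small diameter, so it lies in
one of finitely many fixed foliation boxes. It is a connected subset of a leaf,
and a leaf meets a box in countably many plaques. Hence it lies in one plaque,
where leafwise and ambient distances are uniformly comparable. This proves the
first claim. For the second, cut a leafwise path from $x$ to $y$ into short
pieces.
\end{proof}

\section{Homeomorphisms preserving the unstable foliation}
\label{sec:group}

Let $\Sigma\subset M$ be a non-empty compact union of unstable leaves, each of
which is dense in $\Sigma$. Only the case $\Sigma=M$ is needed for
Theorem~\ref{thm:main}. Let $\cH=\cH(\Sigma)$ be the group of homeomorphisms of
$\Sigma$ which permute the unstable leaves. It is a topological group for the
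uniform distance $\sup_xd(gx,hx)$. Put
\[
 \|g\|=\sup_{x\in\Sigma}\dos(x,gx)\in[0,\infty],
\]
so that $\|g^{-1}\|=\|g\|$ and $\|gh\|\leq\|g\|+\|h\|$. An
\emph{$\eps$-path} is a continuous path in $\cH$ which starts at $\id$ and
along which $\|\cdot\|\leq\eps$.

\begin{lemma}\label{lem:free}
If $g\in\cH$ has a fixed point and $\|g\|\leq r$, then $g=\id$.
\end{lemma}

\begin{proof}
If $gx=x$ and $y$ is $\du$-close to $x$, then $\du(y,gy)\leq r$ by
Lemma~\ref{lem:leafwise}, so $gy=y$ by \eqref{eq:transverse}. Thus the fixed
set is closed and leafwise open. It contains a whole leaf, and that leaf is
dense.
\end{proof}

The next statement is modeled on the theorem of Gleason and Palais that
finite-dimensional locally path-connected groups are Lie groups, and in
particular locally compact \cite[Theorem~7.2]{GleasonPalais}; see
also~\cite{BanakhZdomskyy}. The idea of raising dimension by multiplying with
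short paths is theirs. We give a direct proof which involves no dimension
theory or Lie theory.

\begin{proposition}\label{prop:compact}
There are $\eps>0$ and a compact set $\cK\subset\cH$ which contains every
$\eps$-path.
\end{proposition}

\begin{proof}
Suppose not. Let $n=\dim M+1$, fix $x_0\in\Sigma$, and take $\eta>0$ such that
$2n\eta\leq r$ and the closed $n\eta$-ball about $x_0$ lies in a coordinate
chart of $M$. For $k=0,\dots,n$ we construct continuous maps
\[
 F_k\colon[0,1]^k\to\cH,\qquad \|F_k(u)\|\leq k\eta,
\]
under which any two opposite faces of the cube have disjoint images.

Start with $F_0=\id$. Suppose that $F_k$ is given, and let $A$ be its image.
The set $AA^{-1}$ is compact, so for every $\eps\in(0,\eta]$ there is an
$\eps$-path $\sigma\colon[0,1]\to\cH$ with $\sigma(1)\notin AA^{-1}$. Put
\[
 F_{k+1}(u,t)=\sigma(t)F_k(u).
\]
The faces $t=0$ and $t=1$ have the disjoint images $A$ and $\sigma(1)A$. Since
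$F_{k+1}(u,t)$ is within uniform distance $\eps$ of $F_k(u)$, the other pairs
of opposite faces still have disjoint images if $\eps$ is small enough.

Now apply Theorem~\ref{thm:BU} to the map $u\mapsto F_n(u)(x_0)$ from the
sphere $\partial[0,1]^n$ to the chart. We get points $u,u'$, symmetric about
the center of the cube, such that $F_n(u')^{-1}F_n(u)$ fixes $x_0$. By
Lemma~\ref{lem:free}, $F_n(u)=F_n(u')$. But $u$ and $u'$ lie on opposite faces,
a contradiction.
\end{proof}

\section{Proofs}
\label{sec:proofs}

Here we prove Theorem~\ref{thm:main} and then Addendum~\ref{add:always}. We
place between the two given flows a third flow $Z^t$, which differs from $Y^t$
only along unstable leaves and from some $X^{\lambda t}$ only along stable
leaves. Each difference is then removed by a geometric series. The points
$Z^tx$ and the times $\beta(x,t)$ below already occur in \cite{Burniol} and
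\cite[Lemma~4.1]{Gogolev}, and both papers use minimality much as we do in
Lemma~\ref{lem:free}. The correcting maps come from
\cite{Abe,Burniol,Gogolev}, where they are used along unstable leaves, and the
final injectivity argument is the one in~\cite{Burniol}.

If $X^t$ is a constant roof suspension, then (ii) holds with $E=E^s$. So, by
Theorem~\ref{thm:alternative}, for Theorem~\ref{thm:main} it suffices to prove
(i) when $\Wu$ is minimal. We assume this until Section~\ref{sec:suspension},
and take $\eps$ and $\cK$ from Proposition~\ref{prop:compact} with $\Sigma=M$.

Identify $N$ with $M$ by the unstable equivalence $\varphi$. Then $Y^t$ is a
continuous flow on $M$ which permutes the leaves of $\Wu$. These leaves carry a
second distance $\du_Y$, which $Y^{-t}$ contracts. By Lemma~\ref{lem:leafwise},
\begin{equation}\label{eq:compare}
 \du_Y\leq L(1+\du),\qquad \du\leq L(1+\du_Y).
\end{equation}

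\subsection{The intermediate flow}

For small $t$ we use \eqref{eq:product} to define a point $Z^tx$ and a small
time $\beta(x,t)$ by
\[
 Z^tx\in\Ws_{\mathrm{loc}}\bigl(X^{\beta(x,t)}x\bigr)\cap
 \Wu_{\mathrm{loc}}(Y^tx).
\]
Both are continuous in $(x,t)$. As $t\to0$, the distances $\dos(x,Z^tx)$ and
$\du(Z^tx,Y^tx)$ tend to zero uniformly in $x$.

\begin{lemma}\label{lem:flow}
The maps $Z^t$ extend to a continuous flow which permutes the unstable leaves.
\end{lemma}

\begin{proof}
Let $s$ and $t$ be small. Both $Z^sZ^tx$ and $Z^{s+t}x$ are $\dos$-close to
$x$. Both are also $\du$-close to $Y^{s+t}x$: indeed, $Z^sZ^tx$ is $\du$-close
to $Y^sZ^tx$, which is $\du$-close to $Y^sY^tx$ by Lemma~\ref{lem:leafwise}
applied to $\{Y^s:|s|\leq1\}$. All this is uniform in $x$, so
$Z^sZ^t=Z^{s+t}$ by \eqref{eq:transverse}. Since $Z^0=\id$, the formula
$Z^t=(Z^{t/n})^n$, with $n$ large, defines a flow. It permutes the unstable
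leaves in the same way as $Y^t$.
\end{proof}

\begin{lemma}\label{lem:drift}
There is $\lambda\in\R$ such that $\beta(x,t)=\lambda t$ for all $x$ and all
small $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:rates}, $\|X^TgX^{-T}\|\leq C\|g\|$ for $T\geq0$. So if $t$ is
small, then $s\mapsto X^TZ^{st}X^{-T}$, $0\leq s\leq1$, is an $\eps$-path for
every $T\geq0$. Fix such a $t$. The maps $g_T=X^TZ^tX^{-T}$ all lie in $\cK$,
and along some sequence $T\to\infty$ they converge uniformly to some $g\in\cH$.

Put $b_T(x)=\beta(X^{-T}x,t)$. Stable contraction gives
\[
 \sup_x\ds\bigl(g_Tx,X^{b_T(x)}x\bigr)\longrightarrow0,\qquad T\to\infty.
\]
For $b$ in a small compact neighborhood of $0$, the map
$(x,b)\mapsto(x,X^bx)$ is injective and so has a uniformly continuous inverse.
Hence, along our sequence, $b_T$ converges uniformly to a small function $b$
with $gx=X^{b(x)}x$. For any $x_0$ the map $X^{-b(x_0)}g$ fixes $x_0$, so it is
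the identity by Lemma~\ref{lem:free}. Thus $b$ is constant. Every $b_T$ has the
same range as $\beta(\cdot,t)$, so $\beta(\cdot,t)$ is a constant $\beta(t)$ as
well.

For small $s$ and $t$ the point $Z^{s+t}x=Z^sZ^tx$ is $\ds$-close to
$X^{\beta(s)}Z^tx$, and hence to $X^{\beta(s)}X^{\beta(t)}x$. Uniqueness in
\eqref{eq:product} gives $\beta(s+t)=\beta(s)+\beta(t)$. Being continuous,
$\beta$ is linear.
\end{proof}

Write $V^t=X^{\lambda t}$. We have shown that, for some $\delta>0$,
\begin{equation}\label{eq:between}
 \du(Y^tx,Z^tx)\leq1,\qquad \ds(Z^tx,V^tx)\leq1,
 \qquad x\in M,\ |t|\leq\delta.
\end{equation}

\subsection{The correcting maps}

\begin{lemma}\label{lem:correct}
Let $\rho$ be $\ds$ or $\du_Y$, and let $A^t,B^t$ be continuous flows on $M$.
Suppose that $\rho(A^tx,A^ty)\leq Ce^{-\mu t}\rho(x,y)$ for some $\mu>0$ and
all $t\geq0$, and that $\rho(A^tx,B^tx)\leq D$ for all $x$ and all
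$|t|\leq\delta$. Then there is $R$ such that the maps $h_T=A^TB^{-T}$ satisfy
\begin{equation}\label{eq:cauchy}
 \rho(h_{T'}x,h_Tx)\leq Re^{-\mu T},\qquad x\in M,\ 0\leq T\leq T'.
\end{equation}
They converge uniformly to a continuous surjection $h$ with $hB^t=A^th$ and
$\rho(hx,x)\leq R$.
\end{lemma}

\begin{proof}
For $0\leq s\leq\delta$ and $z=B^{-T}x$,
\[
 \rho(h_{T+s}x,h_Tx)=\rho\bigl(A^{T+s}B^{-s}z,\,A^{T+s}A^{-s}z\bigr)
 \leq CDe^{-\mu T}.
\]
Summing a geometric series gives \eqref{eq:cauchy}. Since the leaves are
complete, this gives uniform convergence and $\rho(hx,x)\leq R$. A uniform
limit of continuous surjections of a compact space is onto. Finally, let
$T\to\infty$ in $h_TB^t=A^th_{T-t}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:conjugacy}

\emph{Step 1: the unstable correction.}
By \eqref{eq:compare} and \eqref{eq:between}, Lemma~\ref{lem:correct} applies
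to $A^t=Y^{-t}$, $B^t=Z^{-t}$ and $\rho=\du_Y$. It gives a continuous
surjection $\Theta$ with
\begin{equation}\label{eq:theta}
 \Theta Z^t=Y^t\Theta,\qquad \du_Y(\Theta x,x)\leq R.
\end{equation}

\medskip\noindent
\emph{Step 2: $\lambda>0$.}
Unstable leaves are unbounded, so we can fix $x,y$ on one leaf with
$\du_Y(x,y)>2R$. Then $\Theta x$ and $\Theta y$ are distinct points of that
leaf. By \eqref{eq:theta} there is $c>0$ such that
\begin{equation}\label{eq:growth}
 \du_Y(Z^tx,Z^ty)\geq\du_Y(Y^t\Theta x,Y^t\Theta y)-2R\geq ce^{\chi t}-2R,
 \qquad t\geq0.
\end{equation}

Suppose that $\lambda\leq0$, and put $f_t=V^{-t}Z^t$. For $t\geq0$,
$0\leq s\leq\delta$ and $w=Z^tz$, the estimates \eqref{eq:rates} and
\eqref{eq:between} give
\[
 \ds(f_{t+s}z,f_tz)=\ds\bigl(V^{-t-s}Z^sw,\,V^{-t-s}V^sw\bigr)\leq C.
\]
Hence $\ds(f_tz,z)\leq C(1+t/\delta)$ for all $z$, and
\[
 \|X^Tf_tX^{-T}\|\leq C^2e^{-\chi T}(1+t/\delta),\qquad T\geq0.
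\]
For large $T$ it follows that $t\mapsto X^Tf_tX^{-T}$, $0\leq t\leq T^2$, is an
$\eps$-path. Its endpoint $k_T$ lies in $\cK$, and
\[
 Z^{T^2}=\bigl(V^{T^2}X^{-T}\bigr)\circ k_T\circ X^T.
\]
The map in parentheses is $C$-Lipschitz for $\du$, because $\lambda\leq0$.
Lemma~\ref{lem:leafwise} applies to the compact family $\cK$. Therefore
$\du(Z^{T^2}x,Z^{T^2}y)=O(e^{\kappa T})$. In view of \eqref{eq:compare}, this
contradicts \eqref{eq:growth} with $t=T^2$.

\medskip\noindent
\emph{Step 3: the stable correction.}
Since $\lambda>0$, Lemma~\ref{lem:correct} applies to $A^t=V^t$, $B^t=Z^t$ and
$\rho=\ds$. The maps $h_T=V^TZ^{-T}\in\cH$ converge uniformly to a map $h$ with
\[
 hZ^t=V^th.
\]
If $T_0$ is large, then \eqref{eq:cauchy} gives $\|h_Th_{T_0}^{-1}\|\leq\eps$
for all $T\geq T_0$. So each $h_Th_{T_0}^{-1}$ lies on an $\eps$-path, and
$h_T\in\cK h_{T_0}$. This set is compact, hence it contains $h$. In particular
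$h\in\cH$.

\medskip\noindent
\emph{Step 4: the conjugacy.}
Suppose that $\Theta x=\Theta y$. By \eqref{eq:theta},
$\du_Y(Z^tx,Z^ty)\leq2R$ for all $t$. By \eqref{eq:compare} and
Lemma~\ref{lem:leafwise} applied to $h$, the distance
$\du(V^thx,V^thy)=\du(hZ^tx,hZ^ty)$ is bounded. As $V^t$ expands unstable
leaves, $hx=hy$, and so $x=y$. Thus $\Theta$ is a homeomorphism, and
$\psi=h\Theta^{-1}$ satisfies
\[
 \psi Y^t=hZ^t\Theta^{-1}=V^t\psi.
\]
This is (i), and Theorem~\ref{thm:main} is proved.\qed

\subsection{Proof of Addendum~\ref{add:always}}
\label{sec:suspension}

The regularity of $E^u$ was never used, so it remains to prove (i) when $\Wu$
is not minimal. Then both flows are suspensions. Theorem~\ref{thm:alternative}
gives maps $\theta_X,\theta_Y\colon M\to\R/\Z$ with
\[
 \theta_X\circ X^t=\theta_X+t/a,\qquad \theta_Y\circ Y^t=\theta_Y+t/a'.
\]
They have the same fibers, namely the closures of unstable leaves, so they
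differ by a homeomorphism of the circle. After changing the signs of $\theta_Y$
and $a'$ if necessary, we can write $\theta_Y=\theta_X+v\circ\theta_X$ with
$v\colon\R/\Z\to\R$ continuous. The map
\[
 g(x)=X^{a\,v(\theta_X(x))}(x)
\]
satisfies $\theta_X\circ g=\theta_Y$. It permutes the fibers and agrees on each
of them with a time map of the flow, so it is a homeomorphism permuting the
unstable leaves. Replacing $\varphi$ by $g\circ\varphi$, we may assume that
$\theta_X=\theta_Y$.

Lemma~\ref{lem:flow} does not use minimality. Since $\theta_X$ is constant on
stable and on unstable leaves, evaluating it at $Z^tx$ gives
$\beta(x,t)=(a/a')t$ for small $t$. This is the conclusion of
Lemma~\ref{lem:drift}, so \eqref{eq:between} holds.

After that point minimality entered only through
Proposition~\ref{prop:compact}, in Steps~2 and~3. The paths used there consist
of maps which move points along stable leaves, and which therefore preserve
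every fiber. We apply the proposition to their restrictions to a fiber
$\Sigma$. In Step~2 we take the fiber containing $x$ and $y$, and let $T$ run
through multiples of $a$, so that $X^T\Sigma=\Sigma$. In Step~3 we obtain
$h|_\Sigma\in\cH(\Sigma)$ for every fiber $\Sigma$. So the continuous map $h$
is again a homeomorphism of $M$ permuting the unstable leaves. Steps~1 and~4
are unchanged.\qed

\section{Proof of Theorem~\ref{thm:extension}}
\label{sec:extension}

In the minimal case, all that we used about $Y^t$ is that it permutes its
unstable leaves and contracts them exponentially in backward time. This holds
for a partially hyperbolic flow.

For $X^t$ we enlarge the time parameter. Fix a $K$-invariant metric, so that
each $R_k$ preserves $\Ws$, $\Wu$, $\ds$ and $\du$. For
$\beta=(s,k)\in\R\times K$ write $X^\beta=R_k\circ X^s$, and let $X^{-\beta}$
be its inverse. These maps belong to $\cH(M)$ and commute with the flow. Let
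$\Wos$ now denote the pullback by $\pi$ of the weak stable foliation of the
base. It is tangent to $E^s\oplus\R X\oplus\ker D\pi$. The estimates
\eqref{eq:rates} persist, because $DX^t$ preserves $X$ and the vector fields
generating the action of $K$. Statements \eqref{eq:product} and
\eqref{eq:transverse} persist with $\beta$ near the identity of $\R\times K$,
because local stable and unstable leaves project homeomorphically onto those of
the base and $K$ acts simply transitively on fibers.

With this notation Section~\ref{sec:group} and the proofs of
Lemmas~\ref{lem:flow} and~\ref{lem:drift} apply as written, up to the last two
sentences of the latter. These now say that $t\mapsto\beta(t)$ is a continuous
local homomorphism into $\R\times K$. It extends to a homomorphism
$t\mapsto(\lambda t,k(t))$, and \eqref{eq:between} holds with
\[
 V^t=R_{k(t)}\circ X^{\lambda t}.
\]
This flow changes $\ds$ and $\du$ exactly as $X^{\lambda t}$ does. So
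Section~\ref{sec:conjugacy} applies without change, and gives $\lambda>0$ and a
homeomorphism $\psi$ with $\psi\circ Y^t=V^t\circ\psi$.\qed

\end{document}
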